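# The Sobolev stability threshold of stably stratified Couette flow is 1/6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Boussinesq equations near Couette flow with Richardson number greater than $1/4$. We prove asymptotic stability for perturbations of size $c\,\nu^{1/6}|\log\nu|^{-7/6}$ in a fixed Sobolev space. The best previous exponent was $1/3$. The exponent $1/6$ is sharp: there are smooth perturbations of size $\nu^{1/6}|\log\nu|^{3}$ whose density overturns and whose vorticity becomes much larger than the background shear. For $\nu=0$ we prove nonlinear inviscid damping for Sobolev data of size $\varepsilon$ up to time $c\,\varepsilon^{-2}|\log\varepsilon|^{-2}$. The main point is that buoyancy cancels the leading echo interaction.

## 1. Introduction

On $\mathbb T\times\mathbb R$, for $0\le\nu\le1$, consider
$$\partial_tv+v\cdot\nabla v+\nabla P=\nu\Delta v-\rho e_2,\qquad \partial_t\rho+v\cdot\nabla\rho=\nu\Delta\rho,\qquad \operatorname{div}v=0 .$$
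Fix $\gamma>1/2$, so that the Richardson number $\gamma^2$ exceeds $1/4$. Write $v=(y,0)+u$ and $\rho=1-\gamma^2y+\gamma\theta$. The perturbation $W=(u,\theta)$ solves
$$Du+u_2e_1+\nabla p=-\gamma\theta e_2,\qquad D\theta=\gamma u_2,\qquad \operatorname{div}u=0,\tag{1}$$
where
$$D=\partial_t+y\partial_x+u\cdot\nabla-\nu\Delta .$$
The vorticity $\omega=\partial_xu_2-\partial_yu_1$ satisfies $D\omega=-\gamma\partial_x\theta$.

We prescribe the datum $W_{in}$ at time $t=1$. We write $f_0$ for the $x$-average of $f$, and $f_{\ne}=f-f_0$. The average of $u_2$ vanishes, and $u_0$ denotes the average of $u_1$. The norm $\|\cdot\|$ is that of $L^2$. Constants depend only on $\gamma$ unless indicated otherwise.

### Known results

For the inviscid linearized equations, $u_{1\ne}$ and $\theta_{\ne}$ decay like $t^{-1/2}$, $u_2$ decays like $t^{-3/2}$, and $(\omega,\nabla\theta)$ grows like $t^{1/2}$ [YL, BCD]. The threshold problem asks for which $\alpha$ perturbations of size $\nu^\alpha$ are nonlinearly stable.

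* Zhai and Zhao [ZZ] proved Sobolev stability for $\alpha=1/2$.
* Knobel [K] and Ren and Wei [RW] improved this to $\alpha=1/3$, the exponent known without stratification [MZ]. Ren and Wei need only $H^s$ data with $s>2$, and allow a range of unequal diffusivities. An echo heuristic in [K, §2] suggests that $1/3$ is optimal.
* For $\nu=0$, Bedrossian, Bianchini, Coti Zelati and Dolce [BBCD] proved the linear rates for $t\le c\varepsilon^{-2}$, for data of size $\varepsilon$ in Gevrey classes of index less than 2. They considered this regularity likely to be sharp. They also predicted large adverse density gradients at later times.

### New results

Throughout, $N=600$. We have not tried to optimize this number.

**Theorem 1 (stability).** There are $c,\nu_0,C>0$ with the following property. If $0<\nu\le\nu_0$, $\operatorname{div}u_{in}=0$ and
$$\varepsilon:=\|W_{in}\|_{H^N}\le c\,\nu^{1/6}|\log\nu|^{-7/6},$$
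then the solution of (1) is global and tends to zero in $H^2$. For all $t\ge1$,
$$\|(u_{1\ne},\theta_{\ne})\|+t\|u_2\|+t^{-1}\|\nabla W_{\ne}\|\le C\varepsilon\, t^{-1/2}e^{-\nu^{1/3}t/5},\qquad \|W_0\|_{H^1}\le C\varepsilon,$$
$$\|W\|_{W^{1,\infty}}\le C\varepsilon\,\nu^{-1/6}|\log\nu|^{1/6}\le C|\log\nu|^{-1}.$$

**Theorem 2 (inviscid damping in Sobolev spaces).** Let $\nu=0$, and let $\varepsilon=\|W_{in}\|_{H^N}$ be small, with $\operatorname{div}u_{in}=0$. Then the solution exists for $1\le t\le c\,\varepsilon^{-2}|\log\varepsilon|^{-2}$. On this interval, for $p=2$ and $p=\infty$,
$$\|(u_{1\ne},\theta_{\ne})\|_{L^p}+t\|u_2\|_{L^p}+t^{-1}\|\nabla W_{\ne}\|_{L^p}\le C\varepsilon t^{-1/2},\qquad \|W_0\|_{W^{1,p}}\le C\varepsilon.\tag{2}$$

**Theorem 3 (overturning).** There are $c,T_0>0$ with the following property. For $T\ge T_0$, $A\ge1$ and $0\le\nu\le T^{-3}$, there is a Schwartz datum with
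$$\|W_{in}\|_{H^s}\le C_sA^2T^{-1/2}\log^2T\quad\text{for every }s,$$
whose solution is smooth on $[1,T]$ and satisfies
$$\sup_{t\le T,\,x,\,y}|\omega|\ge cA,\qquad \sup_{t\le T,\,x,\,y}\partial_y\rho\ge cA-\gamma^2 .$$

Take $T=\nu^{-1/3}$ and $A=|\log\nu|^{1/4}$. Theorem 3 then gives data of size at most $\nu^{1/6}|\log\nu|^3$ for which both suprema tend to $+\infty$ as $\nu\to0$. Hence:

* If $\alpha>1/6$, every perturbation of size $\nu^\alpha$ in $H^N$ stays $o(1)$ in $W^{1,\infty}$ and decays.
* If $\alpha<1/6$, some perturbations of size $\nu^\alpha$ overwhelm the background shear and reverse the stratification.

Similarly, for $\nu=0$, some data of size $\varepsilon$ overturn before time $\varepsilon^{-2}|\log\varepsilon|^6$.

This is the sense in which our exponents are sharp. We do not close the logarithmic gaps or describe the flow after overturning. We also do not recover the low regularity of [RW].

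### The idea

The echo heuristic concerns the interaction $w_2\,\partial_y\omega$, where $w$ is a high-frequency part of the velocity that is momentarily unmixed by the shear. The heuristic estimates $\int|w_2|\,dt$.

In a stratified fluid, however, $w_2$ is the material derivative of the displacement of the density surfaces, and buoyancy returns this displacement to zero. We use the displacement to define a new unknown, in the spirit of Alinhac's good unknown [A]. In the new variables all interactions have relative size $\varepsilon t^{1/2}$ rather than $\varepsilon t$.

We also use the linear symmetrizer of [BCD], bounded Fourier weights of the kind used in [BVW, K], and the vector field $\partial_y+t\partial_x$, as in [WZZ].

We take for granted local well-posedness in $H^s$ for $s>2$, and continuation as long as $\|\nabla W\|_{L^\infty}$ stays bounded. By approximation, it suffices to prove estimates for $H^\infty$ solutions.

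## 2. A quadratic form

Let $(k,\xi)$ be dual to $(x,y)$. For $k\neq0$ put
$$\tau=-\xi/k,\qquad \langle\tau\rangle=(1+\tau^2)^{1/2},\qquad \mathbf e=(\tau,1)/\langle\tau\rangle .$$
For $k=0$ put $\tau=\infty$ and $\mathbf e=(1,0)$. The vector $\mathbf e$ is orthogonal to $(k,\xi)$, and $|\mathbf e\cdot\hat w|=|\hat w|$ if $\operatorname{div}w=0$.

For $k\ne0$ the operator $\partial_t+y\partial_x$ becomes $\partial_t+\partial_\tau$, which we denote by a prime. In the variable $z=(\mathbf e\cdot\hat u,\hat\theta)$, the inviscid linearization of (1) is
$$z'=M(\tau)z,\qquad M(\tau)=\begin{pmatrix}-\tau\langle\tau\rangle^{-2}&-\gamma\langle\tau\rangle^{-1}\\ \gamma\langle\tau\rangle^{-1}&0\end{pmatrix}.\tag{3}$$
For $k=0$ it is $\partial_tz=0$.

The form
$$Q=\langle\tau\rangle|z|^2+\gamma^{-1}\tau\operatorname{Re}(z_1\bar z_2)$$
is comparable to $\langle\tau\rangle|z|^2$, because $\gamma>1/2$. Direct differentiation along (3) gives
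$$Q'=\gamma^{-1}\langle\tau\rangle^{-2}\operatorname{Re}(z_1\bar z_2)\le C_0\langle\tau\rangle^{-2}Q .$$

Let $L\ge1$ and $0<\delta\le1/\log(5L)$. Set
$$m(\tau)=\exp\big(-C_0\arctan\tau-\delta\operatorname{arcsinh}\tau-\arctan(\nu^{1/3}\tau)\big).$$
For $|\tau|\le2L$ we have $m\approx1$ and $|m'|\lesssim\langle\tau\rangle^{-1}$. Choose $C_1=C_1(\gamma)$ such that $mQ\le C_1L|z|^2$ there.

Let $\chi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Define
$$\mathcal Q=\chi(\tau/L)\,mQ+\big(1-\chi(\tau/L)\big)C_1L|z|^2,\qquad \mu=\min(\langle\tau\rangle,L).$$
For $U=(V,\zeta)\in\mathbb C^2\times\mathbb C$, let $S(\tau)$ be the real symmetric $3\times3$ matrix defined by
$$SU\cdot\bar U=\mathcal Q(z),\qquad z=(\mathbf e\cdot V,\zeta).$$
We also write $S$ and $\mu$ for the corresponding Fourier multipliers.

**Lemma 4.** Uniformly in $L,\delta,\nu$:

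(a) $\mathcal Q\approx\mu|z|^2$ and $\partial_L\mathcal Q\le\mathcal Q/L$.

(b) $|\partial_\tau S|\lesssim\langle\tau/L\rangle^{-2}$. As $\tau\to\pm\infty$, $S$ tends to $C_1L\operatorname{diag}(1,0,1)$, its value at $k=0$.

(c) Along (3), with $L$ fixed,
$$\mathcal Q'\le-c\delta|z|^2-\frac{\nu^{1/3}}{1+\nu^{2/3}\tau^2}\,\mathcal Q+\frac{C_2}{L}\,\mathcal Q .$$

*Proof.* The first claim in (a) is clear. The second follows from $\partial_L[\chi(\tau/L)]\ge0$ and the choice of $C_1$.

For (b), use $|\partial_\tau\mathbf e|=\langle\tau\rangle^{-2}$. This gives $|\partial_\tau S|\lesssim1$ for $|\tau|\le2L$, and $|\partial_\tau S|\lesssim L\tau^{-2}$ otherwise.

For $|\tau|\le L$, (c) follows by differentiating $mQ$. For $|\tau|\ge L$, we have $(|z|^2)'=-2\tau\langle\tau\rangle^{-2}|z_1|^2$. Hence $\mathcal Q'$ and both negative terms in (c) are $O(|z|^2)=O(\mathcal Q/L)$. ∎

## 3. The linear estimate around a time-dependent flow

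In this section $1\le t\le T$ with $T\ge2$. We take
$$L=Rt,\qquad R=\max(1,2C_2),\qquad \delta=1/\log(5RT).$$
Put
$$[g]_j=\max_{p+q\le j}\|\partial_x^p(t^{-1}\partial_y)^qg\|_{L^\infty}.$$
We assume that the divergence-free field $u$ appearing in $D$ satisfies
$$t[u_{1\ne}]_4+t^2[u_2]_4+\max_{0\le j\le4}t^{(1-j)/2}\|\partial_y^ju_0\|_{L^\infty}\le a.\tag{4}$$

**Lemma 5.** For all $f$ and $g$,
$$\|[S,u\cdot\nabla]f\|\lesssim a\|f\|,\tag{5}$$
$$\|\mu^{1/2}(g\nabla f)\|\lesssim[g]_4\big(\|\mu^{1/2}\nabla f\|+t\|\mu^{1/2}f\|\big).\tag{6}$$

*Proof.* Let $\kappa=(k,\xi/t)$. For $i\in\mathbb Z^2$, let $P_i$ be the Fourier projection onto the box $\kappa\in i+[0,1)^2$. Then
$$\|P_igP_j\|_{L^2\to L^2}\lesssim\langle i-j\rangle^{-4}[g]_4.\tag{7}$$
Indeed, for large $|i-j|$ we may replace $g$ by its smooth projection to $|\kappa|\gtrsim|i-j|$. That projection has supremum $O(|i-j|^{-4}[g]_4)$.

*The nonzero modes in (5).* By Lemma 4(b), $S/t$ is a function of $\kappa$ that is homogeneous of degree zero, and is uniformly bounded and Lipschitz on the unit circle. Let $S_j$ be its value $S(\kappa_j)$ at a nonzero point $\kappa_j$ of box $j$. On boxes $i$ and $j$,
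$$|S-S_j|\lesssim t\langle i-j\rangle/\langle j\rangle .$$
For scalar $g$,
$$P_i[S,g]P_j=(S-S_j)P_igP_j-P_igP_j(S-S_j).$$
Write $u_{\ne}\cdot\nabla=u_{1\ne}\partial_x+(tu_2)\,t^{-1}\partial_y$. Both coefficients have $[\cdot]_4\le a/t$, and both derivatives have size $O(\langle j\rangle)$ on box $j$. Thus
$$\|P_i[S,u_{\ne}\cdot\nabla]P_j\|_{L^2\to L^2}\lesssim a\langle i-j\rangle^{-3},$$
and Schur's test applies.

*The zero mode in (5).* Fix $k$ and repeat the argument with intervals of length $t^{1/2}$ in $\xi$. The symbol $kS$ is uniformly Lipschitz in $\xi$, so it varies by $O(t^{1/2}\langle i-j\rangle)$ over intervals $i$ and $j$. By (4), the analogue of (7) for $u_0$ has right side $at^{-1/2}\langle i-j\rangle^{-4}$. Schur's test completes the proof of (5).

*Proof of (6).* Let $|k,\xi|=(k^2+\xi^2)^{1/2}$ and
$$\mu_+=\min\big((|k,\xi|+L)/\langle k\rangle,\;L\big).$$
Then $\mu_+(\kappa)\lesssim\langle\kappa-\kappa'\rangle^2\mu_+(\kappa')$. By (7) and Schur's test,
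$$\|\mu_+^{1/2}(g\nabla f)\|\lesssim[g]_4\|\mu_+^{1/2}\nabla f\|.$$
Finally, $\mu\lesssim\mu_+$ and $\mu_+^{1/2}|k,\xi|\le\mu^{1/2}(|k,\xi|+L)$. ∎

The next proposition is the key estimate. In it, $w_1,w_2,h,q$ take values in $\mathbb R^d$, and $\mathbf s,\mathbf b$ are $d\times d$ matrix functions. The matrix $J$ is constant, diagonal and nonnegative. We write
$$D_J=D+J/t,\qquad \dot{\mathbf c}=D\mathbf c+[J,\mathbf c]/t .$$

**Proposition 6.** There is $c_*>0$ with the following property. Suppose that on $[1,T']\subset[1,T]$,
$$\begin{aligned}D_Jw+(1+\mathbf s)w_2e_1+\nabla q&=-\gamma he_2+F,\qquad \operatorname{div}w=0,\\ D_Jh&=\gamma(1+\mathbf b)w_2+G.\end{aligned}\tag{8}$$
Assume (4), and
$$[\mathbf s]_5+[\mathbf b]_5+t\|\dot{\mathbf s}\|_{L^\infty}+t\|\dot{\mathbf b}\|_{L^\infty}\le a,\qquad \|(F,G)\|\le\frac at\|(w,h)\|.\tag{9}$$
If $a(\log T+\nu T^3)\le c_*$, then on $[1,T']$
$$\|(w,h)(t)\|\le Ct\,\|(w,h)(1)\|.$$

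*Proof.* Define the good unknowns
$$\zeta=(1+\mathbf b)^{-1}h,\qquad \phi=\gamma^{-1}\mathbf s\zeta,\qquad V=w+\phi e_1,\qquad U=(V,\zeta),$$
and let $z=(\mathbf e\cdot\hat V,\hat\zeta)$. Since $\|\phi\|\lesssim a\|\zeta\|$, we have $\|U\|\approx\|z\|\approx\|(w,h)\|$.

Apply the product rule
$$D_J(\mathbf cf)=\mathbf cD_Jf+\dot{\mathbf c}f-2\nu\nabla\mathbf c\cdot\nabla f$$
to $h=(1+\mathbf b)\zeta$ and to $\phi$. The leading term of $D_J\zeta$ is $\gamma w_2$. So the leading term of $D_J\phi$ is $\mathbf sw_2$, which cancels the term $\mathbf sw_2e_1$ in (8). Since $V_2=w_2$, we get
$$\begin{aligned}D_JV+V_2e_1+\nabla q&=-\gamma\zeta e_2-\gamma\mathbf b\zeta e_2+\tilde F,\\ D_J\zeta&=\gamma V_2+\tilde G,\end{aligned}\tag{10}$$
where
$$\tilde G=(1+\mathbf b)^{-1}\big(G-\dot{\mathbf b}\zeta+2\nu\nabla\mathbf b\cdot\nabla\zeta\big),\qquad \tilde F=F+\gamma^{-1}\big(\mathbf s\tilde G+\dot{\mathbf s}\zeta-2\nu\nabla\mathbf s\cdot\nabla\zeta\big)e_1 .$$
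By (9),
$$(\tilde F,\tilde G)=H+\nu\,\mathbf g\cdot\nabla\zeta,\qquad \|H\|\lesssim\frac at\|U\|,\qquad [\mathbf g]_4\lesssim at .$$

Let $E=\langle SU,U\rangle$ and $\mathcal D=\langle S\nabla U,\nabla U\rangle$, summed over the $d$ components. We list all contributions to $dE/dt$.

*The main terms.* Keep only $\partial_t+y\partial_x$ in $D_J$, and omit $\tilde F,\tilde G$. Let $k\ne0$. Incompressibility of $w$ reads $\hat V_1-\tau\hat V_2=\hat\phi$. Since $\langle\tau\rangle z_1=\tau\hat V_1+\hat V_2$, the pressure drops out and
$$(\langle\tau\rangle z_1)'=-\gamma z_2+\hat\phi-\gamma\widehat{\mathbf b\zeta},\qquad z_2'=\gamma\hat V_2=\frac{\gamma z_1}{\langle\tau\rangle}-\frac{\gamma\tau\hat\phi}{\langle\tau\rangle^2}.$$
Thus
$$|z'-M(\tau)z|\lesssim\langle\tau\rangle^{-1}\big(|\hat\phi|+|\widehat{\mathbf b\zeta}|\big).$$
The factor $\langle\tau\rangle^{-1}$ cancels the weight $\mu\le\langle\tau\rangle$ in $\mathcal Q$. For $k=0$ we have $\hat V_2=0$, and these terms do not change $z$.

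By Lemma 4(a),(c), the main terms and the time dependence of $L$ together contribute at most
$$\frac{3}{2t}E-c\delta\|U\|^2+Ca\|U\|^2.$$

*Transport.* Since $u\cdot\nabla$ is skew-adjoint, it contributes $-\langle[S,u\cdot\nabla]U,U\rangle$. This is $O(a\|U\|^2)$ by (5).

*Diffusion and $J$.* Diffusion contributes $-2\nu\mathcal D$. The contribution of $J/t$ is nonpositive.

*Forcing.* Since $|S|\lesssim t$, the term $H$ contributes $O(a\|U\|^2)$. By (6), the term $\nu\mathbf g\cdot\nabla\zeta$ contributes at most
$$C\nu at\,E^{1/2}(\mathcal D^{1/2}+tE^{1/2})\le\nu\mathcal D+C\nu at^2E .$$

Altogether,
$$\frac{dE}{dt}+(c\delta-Ca)\|U\|^2\le\Big(\frac32+Ca\nu T^3\Big)\frac Et .$$
For small $c_*$ this gives $E(t)\le t^2E(1)$. Since $\|U(t)\|^2\lesssim E(t)$ and $E(1)\lesssim\|U(1)\|^2$, the proof is complete. ∎

## 4. Nonlinear estimates

Let
$$Z_1=\partial_x,\qquad Z_2=t^{-1/2}(\partial_y+t\partial_x),\qquad\text{so that}\quad \partial_y=t^{1/2}Z_2-tZ_1 .$$
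The factor $t^{-1/2}$ accommodates the phase drift caused by $u_0$, so that no nonlinear change of coordinates is needed. These fields commute with $\nabla$, and
$$\Big(\partial_t+y\partial_x+\frac{\alpha_2}{2t}\Big)Z^\alpha=Z^\alpha(\partial_t+y\partial_x).\tag{11}$$
Define
$$\|f\|_{(j)}=\sum_{|\alpha|\le j}\|Z^\alpha f\|,\qquad |f|_{(j)}=\sum_{|\alpha|\le j}\|Z^\alpha f\|_{L^2\cap L^\infty}.$$
We have $\|f\|_{(j)}\approx\|\Lambda^j\hat f\|$, where $\Lambda=1+|k|+t^{-1/2}|\xi+kt|$. Cauchy–Schwarz gives
$$|f|_{(j)}\lesssim t^{1/4}\|f\|_{(j+2)}.\tag{12}$$

**Proposition 7.** There is $c_0>0$ with the following property. Let $0\le\nu\le1$ and $T\ge2$, and suppose that $\varepsilon=\|W_{in}\|_{H^N}$ satisfies
$$\varepsilon T^{1/2}(\log T+\nu T^3)\le c_0 .$$
Then the solution exists on $[1,T]$ and satisfies (2) there, together with
$$\|W_0\|_{H^3}\lesssim\varepsilon+\varepsilon^2t.\tag{13}$$
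If also $\nu T^{5/2}\le1$, then
$$t^{1/2}\|W_{\ne}\|_{(3)}+t^{3/2}\|u_2\|\lesssim\varepsilon\big(e^{-\nu t^3/9}+t^{-30}\big).\tag{14}$$

*Proof.* Let $n=400$ and
$$X=(t^{-1/2}\omega_{\ne},\;t^{1/2}\partial_x\theta),\qquad Y=(u_0,\theta_0,\partial_yu_0,\partial_y\theta_0).$$
Initially $|(X,Y)|_{(n)}\lesssim\varepsilon$. We assume that on $[1,T']\subset[1,T]$
$$|(X,Y)|_{(n)}\le K\varepsilon,\tag{15}$$
and we improve $K$ to $K/2$. We will choose $K$ large, and then $c_0$ small. In particular $K\varepsilon T^{1/2}\le1$. In Steps 1–3 the implicit constants do not depend on $K$.

**Step 1: elliptic estimates.** Let $\psi=\Delta^{-1}\omega_{\ne}$, so that $u_{\ne}=(-\partial_y\psi,\partial_x\psi)$. Write
$$t^{3/2}\partial_x^2\psi=X_1+\mathcal E,\qquad \hat{\mathcal E}=(t^2\langle\tau\rangle^{-2}-1)\hat X_1 .$$
We have $|\tau-t|\le t^{1/2}\Lambda$. If $|\tau-t|\le t/2$, the multiplier defining $\mathcal E$ is $O(t^{-1/2}\Lambda)$. Otherwise $\Lambda\ge t^{1/2}/2$, and the multiplier is $O(t^2)=O(t^{-1/2}\Lambda^5)$. Hence
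$$\|\mathcal E\|_{(j)}\lesssim t^{-1/2}\|X\|_{(j+5)}.\tag{16}$$
Put
$$\Psi=\big(X,\;t^{3/2}\psi,\;t^{3/2}u_2,\;t^{1/2}u_{1\ne},\;t^{1/2}\theta_{\ne}\big).$$
The operator $\partial_x^{-1}$ is bounded in $L^2$ and $L^\infty$ on functions with zero $x$-average. So (12) and (16) imply
$$\|\Psi\|_{(j)}\lesssim\|X\|_{(j+6)},\qquad |\Psi|_{(j)}\lesssim|X|_{(j+1)}+\|X\|_{(j+8)}\lesssim t^{1/4}\|X\|_{(j+8)}.\tag{17}$$
In particular $|\Psi|_{(n-8)}\lesssim K\varepsilon$. Setting $a_t=K\varepsilon t^{1/2}\le1$, we obtain pointwise, for $|\beta|\le n-9$,
$$|Z^\beta W_{\ne}|+t|Z^\beta u_2|\lesssim a_t/t,\qquad |Z^\beta\nabla W|\lesssim a_t,\qquad |Z^\beta u_0|\lesssim a_tt^{-1/2}.\tag{18}$$
For $|\beta|\ge1$ we have the better bound $|Z^\beta u_0|\lesssim a_t/t$, because $Z_1u_0=0$ and $Z_2u_0=t^{-1/2}\partial_yu_0$. Therefore
$$|Z^\beta u\cdot\nabla f|\lesssim\frac{a_t}{t}\,(|Z_1f|+|Z_2f|)\qquad\text{for }1\le|\beta|\le n-9.\tag{19}$$

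**Step 2: the high norm.** Let $w=(Z^\alpha u)_{|\alpha|\le N}$, $h=(Z^\alpha\theta)_{|\alpha|\le N}$ and $J=\operatorname{diag}(\alpha_2/2)$. Apply $Z^\alpha$ to (1) and use (11). The additional terms are
$$\binom\alpha\beta Z^\beta u\cdot\nabla Z^{\alpha-\beta}W,\qquad 0\ne\beta\le\alpha .$$
Call a term *acceptable* if its $L^2$ norm is $O(a_tt^{-1}\|W\|_{(N)})$.

If $|\beta|\le N/2$, the term is acceptable by (19).

If $|\beta|>N/2$, use $\partial_yu_1=-\omega+\partial_xu_2$ and $\partial_yu_2=-\partial_xu_1$. By (18), every term containing a factor $\partial_xZ^{\alpha-\beta}W$ is acceptable. The remaining terms have the form in (8), with
$$\mathbf s_{\alpha\beta}=-\binom\alpha\beta Z^{\alpha-\beta}\omega,\qquad \mathbf b_{\alpha\beta}=-\gamma^{-1}\binom\alpha\beta Z^{\alpha-\beta}\partial_y\theta\qquad(\beta\le\alpha,\ |\beta|>N/2).$$
All other entries of $\mathbf s$ and $\mathbf b$ are zero. By (18), $[\mathbf s]_5+[\mathbf b]_5\lesssim a_t$.

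Next,
$$D\omega=-\gamma\partial_x\theta,\qquad D\partial_y\theta=-(\gamma-\partial_y\theta)\partial_xu_1-(1+\partial_yu_1)\partial_x\theta .$$
By (18), the right sides and their $Z$-derivatives of order at most $N/2$ are $O(a_t/t)$. Commuting these derivatives with $D$ produces errors of the same size, by (11) and (19). Thus $|\dot{\mathbf s}|+|\dot{\mathbf b}|\lesssim a_t/t$.

So (4) and (9) hold with $a=CK\varepsilon T^{1/2}$. For small $c_0$, Proposition 6 gives $\|W\|_{(N)}\lesssim\varepsilon t$. Hence $\|(X,Y)\|_{(N-1)}\lesssim\varepsilon t^{3/2}$.

Interpolate this with (15), with exponent $\vartheta=10/(N-1-n)=10/199$. This yields
$$\|(X,Y)\|_{(n+10)}\lesssim K^{1-\vartheta}\varepsilon\,t^{1/8}.\tag{20}$$

**Step 3: the low norm.** Let $D_0=\partial_t+(y+u_0)\partial_x-\nu\Delta$. From (1),
$$D_0X=\frac1tBX+\mathcal R,\qquad D_0Y=\mathcal R_0,\qquad B=\begin{pmatrix}-1/2&-\gamma\\ \gamma&1/2\end{pmatrix},\tag{21}$$
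where $\mathcal R=(\mathcal R_1,\mathcal R_2)$ and
$$\begin{aligned}\mathcal R_1&=-t^{-1/2}\big[(u_{\ne}\cdot\nabla\omega_{\ne})_{\ne}+u_2\partial_y\omega_0\big],\\ \mathcal R_2&=\gamma t^{-1}\mathcal E-t^{1/2}\partial_x\big[u_{\ne}\cdot\nabla\theta_{\ne}+u_2\partial_y\theta_0\big],\\ \mathcal R_0&=-(\partial_y,\partial_y^2)\,(u_2u_{1\ne},\,u_2\theta_{\ne})_0 .\end{aligned}$$
The matrix $B$ is skew-adjoint for the norm
$$|X|_B^2=|X_1|^2+|X_2|^2+\gamma^{-1}\operatorname{Re}(X_1\bar X_2).$$
Hence the matrices $t^{\pm B}$ are uniformly bounded.

We have the identity
$$u_{\ne}\cdot\nabla=t^{1/2}\big((Z_1\psi)Z_2-(Z_2\psi)Z_1\big).$$
It shows that each quadratic term in $\mathcal R$ and $\mathcal R_0$ is, up to projection in $x$, a coefficient $O(t^{-1})$ times a product $Z^\beta f\,Z^{\beta'}g$. Here $f,g$ are components of $(\Psi,Y)$, and $|\beta|,|\beta'|\le2$.

After up to $n$ further derivatives, bound the factor with fewer derivatives in $L^\infty$ by $CK\varepsilon\le Ct^{-1/2}$. Bound the other factor by (12) and (17). Treat $\mathcal E$ by (12) and (16). The result is
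$$|(\mathcal R,\mathcal R_0)|_{(n)}\lesssim t^{-5/4}\|(X,Y)\|_{(n+10)}\lesssim K^{1-\vartheta}\varepsilon\,t^{-9/8}.$$
Also, for $|\alpha|\le n$,
$$\|[Z^\alpha,u_0]\partial_xX\|_{L^2\cap L^\infty}\lesssim t^{-1/2}|Y|_{(n)}|X|_{(n)}\le t^{-1/2}K^2\varepsilon^2 .$$

Apply $Z^\alpha$ to (21), and multiply the equation for $X$ by $t^{-B}$. The solution operator of $D_0+\alpha_2/(2t)$ is a contraction in $L^2$ and in $L^\infty$. Duhamel's formula gives
$$|(X,Y)|_{(n)}\le C\varepsilon+CK^{1-\vartheta}\varepsilon+CK^2\varepsilon^2T^{1/2}.$$
This is at most $K\varepsilon/2$ for $K$ large and then $c_0$ small.

By (18) and continuation, the solution exists and satisfies (15) on $[1,T]$. From now on $K$ is fixed. Estimate (2) follows from (15) and (17).

Finally, $\|\partial_y(u_2W_{\ne})_0\|_{H^3}\lesssim t^2\|u_2W_{\ne}\|_{(4)}\lesssim\varepsilon^2$. The heat equation for $W_0$ then gives (13).

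**Step 4: viscous decay.** In the quadratic terms of $\mathcal R$, put $Y$ in $L^\infty$ when it occurs, and otherwise put the derivatives of $\psi$ in $L^\infty$. With (16) this gives $\|\mathcal R\|\lesssim t^{-3/2}\|X\|_{(5)}$.

Compute $L^2$ norms using $|\cdot|_B$, and let $I=\|X\|$. Then
$$t^2I^2\le t^2\|\partial_xX\|^2\le2\|\partial_yX\|^2+2tI\|Z_2^2X\| .$$
The energy identity for (21) therefore gives
$$\frac{dI}{dt}\le-\tfrac12\nu t^2I+C(t^{-3/2}+\nu t)\|X\|_{(5)} .$$
Here $\nu t\le t^{-3/2}$. Interpolation with (15) gives $\|X\|_{(5)}\lesssim I^{79/80}\varepsilon^{1/80}$. So $f=(I/\varepsilon)^{1/80}$ is bounded and satisfies
$$\frac{df}{dt}\le-\frac{\nu t^2}{160}f+Ct^{-3/2}.$$
Integrating over $[t/2,t]$ when $t\ge2$, we get $f\lesssim e^{-\nu t^3/640}+t^{-1/2}$. Thus $I\lesssim\varepsilon(e^{-\nu t^3/8}+t^{-40})$.

Interpolating with (15) again,
$$\|X\|_{(9)}\lesssim\varepsilon(e^{-\nu t^3/9}+t^{-30}).$$
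Now (17) gives (14). ∎

## 5. Proofs of Theorems 1 and 2

Theorem 2 is Proposition 7 with $\nu=0$ and $T=c\,\varepsilon^{-2}|\log\varepsilon|^{-2}$.

For Theorem 1, take
$$T=(90|\log\nu|/\nu)^{1/3}.$$
For small $c$ and $\nu_0$, all hypotheses of Proposition 7 hold, and $e^{\nu^{1/3}T}\le\nu^{-1}$. On $[1,T]$ we then have $e^{-\nu t^3/9}+t^{-30}\lesssim e^{-\nu^{1/3}t}$. So (2) and (14) give the asserted bounds on $[1,T]$.

At time $T$, (13) and (14) give
$$\|W_{\ne}(T)\|_{H^3}\lesssim T^3\varepsilon\nu^{10}\lesssim\varepsilon\nu^8,\qquad \|W_0(T)\|_{H^3}\lesssim|\log\nu|^{-2}.\tag{22}$$

For $t\ge T$ put $\bar W=e^{\nu(t-T)\partial_y^2}W_0(T)$ and $\tilde W=W-\bar W$. We make the bootstrap assumption $\|\tilde W\|_{H^3}\le\nu^3$. The nonzero modes solve the viscous linearized Couette system with forcing
$$-\bar u_1\partial_xW_{\ne}-u_2\partial_y\bar W-\operatorname{div}(\tilde u\otimes\tilde W)_{\ne}.\tag{23}$$

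**Decay in $L^2$.** Use the form of Section 2 with $L=\nu^{-1}$ and $\delta=1/\log(5L)$. Set $E=\langle SW_{\ne},W_{\ne}\rangle$ and $\mathcal D=\langle S\nabla W_{\ne},\nabla W_{\ne}\rangle$.

By Lemma 4 and $|\hat u_2|=\langle\tau\rangle^{-1}|\hat u|$,
$$|k|\,|S(k,\xi)-S(k,\xi')|\lesssim|\xi-\xi'|,\qquad |S(k,\xi)|\,|\hat u_2(k,\xi')|\lesssim\langle\xi-\xi'\rangle|\hat u(k,\xi')| .$$
Write the contribution of the first term of (23) as a commutator. By Young's inequality, the first two terms then contribute at most $C\|\bar W\|_{H^3}\|W_{\ne}\|^2$ to $dE/dt$. By (22), this is absorbed by the term $c\delta\|W_{\ne}\|^2$ from Lemma 4(c).

The last term of (23) contributes at most
$$C\nu^{-1}\|\tilde W\|_{L^\infty}\|W_{\ne}\|\|\nabla W_{\ne}\|\le\nu\mathcal D .$$
This uses half of the dissipation. For the other half, note that
$$\nu\tau^2+\frac{\nu^{1/3}}{1+\nu^{2/3}\tau^2}\ge\nu^{1/3}.$$
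Lemma 4(c) now gives $dE/dt\le-(\nu^{1/3}-C_2\nu)E$. Therefore
$$\|W_{\ne}(t)\|^2\lesssim\varepsilon^2\nu^{15}e^{-\nu^{1/3}(t-T)/2}.$$

**Decay in $H^3$.** The space $H^3$ is an algebra, and $\|W\|_{H^3}\le1$. Writing the nonlinearity in divergence form, the usual energy estimate gives
$$\frac d{dt}\|W_{\ne}\|_{H^3}^2+\nu\|\nabla W_{\ne}\|_{H^3}^2\le C\nu^{-1}\|W_{\ne}\|_{H^3}^2 .$$
Apply the inequality $C\nu^{-1}r^6\le\nu r^8+C'\nu^{-7}$ with $r=|k,\xi|\ge1$. We obtain
$$\frac d{dt}\|W_{\ne}\|_{H^3}^2+\|W_{\ne}\|_{H^3}^2\le C\nu^{-7}\|W_{\ne}\|^2,$$
and hence
$$\|W_{\ne}(t)\|_{H^3}\lesssim\varepsilon\nu^4e^{-\nu^{1/3}(t-T)/4}.\tag{24}$$
The heat equation for $\tilde W_0$, which vanishes at time $T$, gives
$$\|\tilde W_0(t)\|_{H^3}^2\lesssim\nu^{-1}\int_T^t\|W_{\ne}\|_{H^3}^4\,ds\lesssim\varepsilon^4\nu^{14}.$$
These two bounds close the bootstrap, so the solution is global.

**Conclusion.** The right side of (24) is $O(\varepsilon t^{-3/2}e^{-\nu^{1/3}t/5})$. The $H^1$ and $W^{1,\infty}$ norms of $\bar W$ do not increase, and they are $O(\varepsilon)$ by (2). This proves the stated estimates for $t\ge T$.

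Finally, $W_0$ solves a heat equation with forcing in $L^1_tH^2$, so it tends to zero in $H^2$. ∎

## 6. Proof of Theorem 3

We follow a wide wave packet beyond the perturbative range, using an analytic norm with decreasing radius. In this section the Fourier transform is normalized by $f=\sum_k\int\hat fe^{i(kx+\xi y)}d\xi$, and we use the variable $\eta=\xi+kt$.

Choose $\hat\varphi$ smooth, even, nonnegative, supported in $[-1,1]$, and with integral $1$. Set
$$b=AT^{-1/2},\qquad \ell=A^2\log^4T,\qquad u_{in}=0,\qquad \theta_{in}=2b\,\varphi(y/\ell)\cos(x-y).$$
Then $\|W_{in}\|_{H^s}\le C_sb\ell^{1/2}$, which is the required bound.

**The equation in Fourier variables.** Let $z=(\mathbf e\cdot\hat u,\hat\theta)$ and $\lambda=1+|k|+\ell|\eta|$. Define
$$\mathcal X=t^{1/2}z\quad(k\ne0),\qquad \mathcal X=(\ell T)^{1/2}z\quad(k=0).$$
For $k\ne0$ put $\mathcal B(t)=\frac1{2t}+M(t)$, so that $\mathcal B(t)=B/t+O(t^{-3})$. For $k=0$ put $\mathcal B=0$. We claim that, at fixed $(k,\eta)$,
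$$\partial_t\mathcal X=\big(\mathcal B(t)-\nu|k,\eta-kt|^2\big)\mathcal X+\mathcal F,\tag{25}$$
where
$$|\mathcal F|\lesssim\frac{\lambda|\mathcal X|}{\ell t}+\frac{(T/\ell)^{1/2}}t\,(\lambda|\mathcal X|)*(\lambda|\mathcal X|).\tag{26}$$

The first term in (26) comes from $|M(t-\eta/k)-M(t)|\lesssim|\eta|/t$. To check this bound, use $|M'(\tau)|\lesssim\langle\tau\rangle^{-2}$ if $|\eta|\le t/2$, and $|M|\lesssim1$ otherwise.

For the second term, let a mode $(k',\eta')$ of $u$ act on a mode $(k'',\eta'')$ of $W$ in $u\cdot\nabla W$. Write $\lambda',\lambda''$ for the corresponding values of $\lambda$. If $k'\ne0$, the symbol of $u\cdot\nabla$ is at most
$$|\hat u|\,\frac{|k'\eta''-k''\eta'|}{|k'|}\le\frac{2\lambda'\lambda''}{\ell}|\hat u| .$$
If $k'=0$, it is at most $|k''||\hat u|$. In terms of $\mathcal X$, the coefficient of $\lambda'\lambda''$ is therefore at most a constant times:

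* $\ell^{-1}t^{-1/2}$, when two nonzero modes produce a nonzero mode;
* $(T/\ell)^{1/2}t^{-1}$, when they produce the zero mode;
* $(\ell T)^{-1/2}$, when one of the two factors is a zero mode.

Two zero modes do not interact. Each coefficient is at most $(T/\ell)^{1/2}t^{-1}$, which proves (26).

**The analytic estimate.** Let $\sigma(t)=2-\log t/\log T$ and
$$\mathcal G_j=\sum_k\int\lambda^je^{\sigma\lambda}|\mathcal X|_B\,d\eta .$$
Since $\lambda$ is subadditive, (25) and (26) imply
$$\frac{d\mathcal G_1}{dt}\le Ct^{-3}\mathcal G_1+\frac1t\Big(-\frac1{\log T}+\frac C\ell+C(T/\ell)^{1/2}\mathcal G_1\Big)\mathcal G_2 .$$
We have $\mathcal G_1(1)\lesssim b$ and $(T/\ell)^{1/2}b=\log^{-2}T$. For large $T$, a continuity argument gives
$$\sup_{[1,T]}\mathcal G_1+\frac1{\log T}\int_1^T\mathcal G_2\,\frac{dt}t\lesssim b.\tag{27}$$

To justify the computation, perform it first for the Galerkin truncations to bounded sets of $(k,\eta)$. The bound (27) is uniform in the truncation. It controls the Lipschitz norm, and hence every Sobolev norm, on $[1,T]$. The truncations therefore converge to a smooth solution on $[1,T]$, and (27) passes to the limit.

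By (26), (27) and Duhamel's formula,
$$\sum_k\int\lambda|\mathcal X-\mathcal X^0|\,d\eta\lesssim\frac1{\log^2T}\int_1^T\mathcal G_2\,\frac{dt}t\lesssim\frac b{\log T},\tag{28}$$
where $\mathcal X^0$ solves (25) with $\mathcal F=0$ and the same datum.

**The lower bound.** The function $\mathcal X^0$ is supported on $k=\pm1$, where
$$\mathcal X^0=b\,\ell\hat\varphi(\ell\eta)\exp\Big(-\nu\int_1^t|k,\eta-ks|^2ds\Big)\,\mathbf x(t).$$
Here $\mathbf x$ is the real solution of $d\mathbf x/dt=\mathcal B(t)\mathbf x$ with $\mathbf x(1)=(0,1)$. The exponential is bounded below on the support, because $\nu T^3\le1$.

Since $\mathcal B-B/t$ is integrable, $t^{-B}\mathbf x(t)$ has a nonzero limit. The nonzero orbits of $t^B$ are ellipses centered at the origin, traversed periodically in $\log t$. So for large $T$ there are times $t_1,t_2\in[cT,T]$ with $|\mathbf x_j(t_j)|\ge c$ for $j=1,2$.

For $k=1$,
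$$\hat\omega=i\langle t-\eta\rangle t^{-1/2}\mathcal X_1,\qquad \widehat{\partial_y\theta}=-i(t-\eta)t^{-1/2}\mathcal X_2 .$$
Integrating in $\eta$ gives the first Fourier coefficient in $x$ on the line $y=0$. The integrands coming from $\mathcal X^0$ have constant phase. By (28), the first Fourier coefficients of $\omega(t_1,\cdot,0)$ and $\partial_y\theta(t_2,\cdot,0)$ therefore have modulus at least
$$cbT^{1/2}-\frac{CbT^{1/2}}{\log T}\ge c'A .$$
This proves the bound for $\omega$.

The maximum of a real function with zero mean is at least half the modulus of its first Fourier coefficient. Also $|\partial_y\theta_0|\lesssim A/T$ by (27). Hence $\max_x\partial_y\theta(t_2,x,0)\gtrsim A$. Since $\partial_y\rho=-\gamma^2+\gamma\partial_y\theta$, the theorem follows. ∎
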